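\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Rm}{\mathcal{R}}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\ind}{ind}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\title{On the optimality of spirals in chiral magnets\\ and cholesteric liquid crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine ground states of the standard energy of a chiral ferromagnet, in which the Dzyaloshinskii--Moriya interaction competes with exchange and easy-axis anisotropy. At zero field, in dimensions two and three, the energy per unit volume is minimized only by one-dimensional periodic spirals if the chirality exceeds an explicit critical value, and only by uniform states otherwise. This also justifies the theory of de Gennes and Meyer for the unwinding of a cholesteric helix. In the plane, the same dichotomy holds for all weak fields, uniformly in the anisotropy. The proof combines an exact splitting of the energy, a rigidity result and a slicing estimate for the cost of ending a stripe.
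\end{abstract}

\section{Introduction}\label{sec:intro}

Let $d\in\{2,3\}$, let $\Lambda$ be a lattice in $\R^d$ and let $T:=\R^d/\Lambda$. For $\kappa>0$ and $K,h\ge0$, the energy of a periodic magnetization $m\in H^1(T;\Sp)$ in a chiral ferromagnet is
\begin{equation}\label{energy}
 \E(m):=\int_T \frac12|\nabla m|^2+\kappa\, m\cdot\curl m+\frac K2(1-m_3^2)+h(1-m_3),
\end{equation}
with $\partial_3=0$ if $d=2$. The second term rewards twisting, whereas the anisotropy $K$ and the field $h$ favor a uniform vertical state. The problem is to minimize $\E(m)/|T|$ over all lattices and all maps.

For planar rotations depending on one horizontal variable, the answer goes back to Dzyaloshinskii \cite{Dz}, de Gennes \cite{dG} and Meyer \cite{Mey}. Set
\[
 \kappa_c:=\frac1\pi\int_0^\pi\sqrt{K\sin^2\theta+2h(1-\cos\theta)}\,d\theta .
\]
For $\kappa\ge\kappa_c$ there is a unique $\lambda\ge0$ such that
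\begin{equation}\label{defP}
 P(\theta):=\sqrt{\lambda+K\sin^2\theta+2h(1-\cos\theta)}\qquad\text{satisfies}\qquad\int_0^\pi P=\pi\kappa .
\end{equation}
For $\kappa<\kappa_c$ we put $\lambda:=0$. If $\kappa>\kappa_c$, then $\lambda>0$ and the solution of $\Theta'=P(\Theta)$, $\Theta(0)=0$, increases by $2\pi$ over a length $2\ell$, where $\ell:=\int_0^\pi P^{-1}$. We call \emph{spirals} the maps
\begin{equation}\label{spiral}
 m(x)=\sin\Theta(x\cdot\nu-t_0)\,\nu\times e_3+\cos\Theta(x\cdot\nu-t_0)\,e_3,\qquad |\nu|=1,\quad\nu\cdot e_3=0,\quad t_0\in\R .
\end{equation}
They consist of parallel stripes of alternating sign of $m_3$, and their energy per unit volume is $-\lambda/2$.

According to the phase diagram of Bogdanov and Hubert \cite{BH}, which was obtained by comparing special configurations, no other pattern does better in zero or weak field. Komineas, Melcher and Venakides \cite[Section 1]{KMV} record this as unproved already for $d=2$ and $h=0$. Our first theorem settles the zero field case, in the plane and in space.

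\begin{theorem}\label{thm:zero}
Let $d\in\{2,3\}$, $h=0$ and $K>0$, so that $\kappa_c=2\sqrt K/\pi$. For every lattice $\Lambda$ and every $m\in H^1(T;\Sp)$,
\begin{equation}\label{main}
 \E(m)\ge-\frac\lambda2|T| .
\end{equation}
If $\kappa>\kappa_c$, equality holds if and only if $m$ is a spiral. If $\kappa\le\kappa_c$, it holds if and only if $m\equiv e_3$ or $m\equiv-e_3$.
\end{theorem}

The second theorem gives the planar phase diagram in a whole strip of fields, including the transition line $\kappa=\kappa_c$ inside this strip.

\begin{theorem}\label{thm:field}
There is a universal constant $h_0>0$ with the following property. Let $d=2$, $K\ge0$ and $0<h\le h_0\kappa^2$. Then \eqref{main} holds for every lattice $\Lambda$ and every $m\in H^1(T;\Sp)$. Equality holds exactly for the spirals if $\kappa>\kappa_c$, and exactly for $m\equiv e_3$ if $\kappa\le\kappa_c$.

For arbitrary $h>0$, the same conclusions hold among maps of degree $\deg m\ge0$.
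\end{theorem}

Some restriction on the field or on the degree is necessary, since arrays of skyrmions violate \eqref{main} at intermediate fields (Remark \ref{rem:skyrmion}). By choosing large lattices, one sees that in Theorem \ref{thm:zero} and in the first part of Theorem \ref{thm:field} the spirals are also strict minimizers under compactly supported perturbations. When the period is not compatible with a spiral, we have the following result.

\begin{corollary}\label{cor:large}
Let $d=2$, $\kappa>\kappa_c$ and $0\le h\le h_0\kappa^2$, and let $m^L$ minimize $\E$ for $\Lambda=L\Z^2$. For all sequences $L_j\to\infty$ and $x_j\in\R^2$, a subsequence of $m^{L_j}(x_j+\cdot)$ converges in $C^\infty_{\rm loc}$ to a spiral.
\end{corollary}

Theorem \ref{thm:zero} also applies to a cholesteric liquid crystal in a magnetic field $He_3$. Its Oseen--Frank energy is
\[
 \E_{OF}(m):=\frac12\int_T K_1(\dive m)^2+K_2(m\cdot\curl m+\kappa)^2+K_3|m\times\curl m|^2-\chi_aH^2m_3^2 .
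\]
We assume that the twist constant is the smallest one, as it is in the usual materials.

\begin{corollary}\label{cor:chol}
Let $d=3$, $K_1,K_3\ge K_2>0$, $\chi_a,H>0$ and $H_c:=\frac\pi2\kappa\sqrt{K_2/\chi_a}$. Among all periodic maps, the minimizers of $\E_{OF}(m)/|T|$ are the spirals with $K=\chi_aH^2/K_2$ and $h=0$ if $H<H_c$, and the constants $\pm e_3$ if $H\ge H_c$.
\end{corollary}

Indeed, $\int_T|\nabla m|^2=\int_T(\dive m)^2+|\curl m|^2$. Hence, up to a fixed multiple of $|T|$, the difference $\E_{OF}-K_2\E$ equals $\frac12\int_T(K_1-K_2)(\dive m)^2+(K_3-K_2)|m\times\curl m|^2$. This is non-negative and vanishes on spirals and on constants. The value $H_c$ is the critical field predicted in \cite{dG,Mey}.

\medskip

The plan of the proof has a parallel in the work of Goldman and Runa \cite{GR} on stripes for a perimeter with non-local repulsion. By a pointwise identity, they separate a one-dimensional part of the energy from a non-negative term which couples orthogonal directions. They then conclude by slicing and by a rigidity result. Their energy has preferred axes and \eqref{energy} has no preferred horizontal axis, so none of their estimates applies here. We split instead in a frame carried by $m$ itself. The outcome (Lemma \ref{lem:split}) is the identity
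\begin{equation}\label{splitintro}
 \E(m)=-\frac\lambda2|T|+\Rm(m)-\mu\deg m ,
\end{equation}
in which the last term is absent if $h=0$. The remainder $\Rm$ contains a product of derivatives in orthogonal directions. It is non-negative because the weight of this product is less than one, which is a statement about the one-dimensional profile alone (Proposition \ref{prop:1d}). The rigidity result, Proposition \ref{prop:rigidity}, shows that $\Rm$ vanishes only on spirals and constants. This gives Theorem \ref{thm:zero}.

For $h>0$ and $\kappa=1$, each unit of negative degree gains the amount $|\mu|\les h|\log h|^2$. Negative degree is produced by stripes which end, and these ends play the role of the corners in \cite{GS,GR}. Near $\kappa_c$ they can be very cheap, since a stripe may close up along a large circle. We slice along a level set of $m_3$ and use a theorem of Pestov and Ionin \cite{PI} to show that a closed domain either has a curved boundary or contains a large disc. In both cases it costs at least a multiple of $h^{3/5}$, which exceeds the gain (Proposition \ref{prop:degree}). Our constant $h_0$ is not explicit and we do not locate the transition to the skyrmion lattice. The case $d=3$, $h>0$ is not treated.

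\medskip

For $K=h=0$ the optimality of helices is classical and follows by completing a square. Otherwise, the results on the modulated phase that we know of concern one-dimensional competitors \cite{MS,RSN}, or confined cholesterics with weak chirality \cite{Bed}. Much more is known about isolated skyrmions in a uniform background, starting with \cite{Mel}. The closest work is that of Di Fratta, Muratov, Simon and Slastikov \cite{DMSS}, who prove that the minimizing skyrmion is unique and radial for $d=2$, $h=0$ and all $\kappa<\kappa_c$; see \cite{Du,Li} for $h>0$. In view of \cite{DMSS}, we claim no novelty for the case $d=2$, $\kappa\le\kappa_c$ of Theorem \ref{thm:zero}. Identities with a square and a degree term are known for the special potential proportional to $(1-m_3)^2$, see \cite{DM,BRS,IMRS}. The use of null Lagrangians and Jacobians to prove minimality of maps into the sphere is also classical \cite{BCL,Lin}. What is specific to \eqref{splitintro} is the choice of weights, which are built from the spiral. For exact stripes in non-local isoperimetric problems we refer to \cite{DR,Reg}.

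\medskip

Section \ref{sec:not} fixes the notation. The splitting is derived in Section \ref{sec:func}. Section \ref{sec:rigidity} contains the rigidity result and the proof of Theorem \ref{thm:zero}, and Section \ref{sec:field} the proofs of Theorem \ref{thm:field} and Corollary \ref{cor:large}. The one-dimensional estimates are proved in Section \ref{sec:1d}.

\section{Notation}\label{sec:not}

We write $f\les g$ if $f\le Cg$ for a universal constant $C$. Maps on $T$ are identified with periodic maps on $\R^d$, and $\R^2$ with the horizontal plane of $\R^3$. The open disc of center $x$ and radius $\rho$ is $B_\rho(x)$. A dilation changes $(\kappa,K,h,\lambda)$ into $(1,K/\kappa^2,h/\kappa^2,\lambda/\kappa^2)$, so we may take $\kappa=1$ whenever convenient. Throughout, $s:=\sin\theta$ and $c:=\cos\theta$.

\subsection{Maps into the sphere}

Let $m\in H^1_{\rm loc}(\R^d;\Sp)$ and $\theta:=\arccos m_3\in[0,\pi]$. On $\{|m_3|=1\}$ we have $\nabla m=0$ a.e. On $\{|m_3|<1\}$ we write
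\[
 m=s\,n+c\,e_3,\qquad n=(\cos\varphi,\sin\varphi,0),\qquad\nu:=e_3\times n,
\]
and define the vectors $\nabla\theta$ and $Y$ by
\[
 \partial_jm=\partial_j\theta\,(c\,n-s\,e_3)+Y_j\,\nu .
\]
For smooth maps, $Y=s\nabla\varphi$. Since $(m,\,cn-se_3,\,\nu)$ is a positive orthonormal frame,
\begin{equation}\label{frame}
 |\nabla m|^2=|\nabla\theta|^2+|Y|^2,\qquad m\cdot\curl m=-\nu\cdot\nabla\theta+(c\,n-s\,e_3)\cdot Y .
\end{equation}
As in \cite{BCL}, we let $D_i:=m\cdot(\partial_jm\times\partial_km)$ for $(i,j,k)$ a cyclic permutation of $(1,2,3)$. Then $D=\nabla\theta\times Y$ on $\{|m_3|<1\}$, and $D=0$ a.e.\ on each level set of $m_3$. For $d=2$ only $D_3$ is non-zero, and
\[
 \deg m:=\frac1{4\pi}\int_TD_3 .
\]
We will need two standard families of null Lagrangians.

\begin{lemma}\label{lem:null}
Let $m\in H^1(T;\Sp)$.
\begin{itemize}
\item[i)] Let $b\in C^1([0,\pi])$ with $b(0)=b(\pi)=0$. Then $b(\theta)\nu\in H^1(T)$, so its divergence has integral zero. This divergence vanishes a.e.\ on $\{|m_3|=1\}$, and elsewhere
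\begin{equation}\label{divb}
 \dive(b(\theta)\nu)=b'(\theta)\,\nu\cdot\nabla\theta-\frac{b(\theta)}s\,n\cdot Y .
\end{equation}
\item[ii)] Let $f:\Sp\to\R$ be bounded, and continuous outside finitely many level sets of the third coordinate. If $\int_{\Sp}f=0$, then $\int_Tf(m)D=0$. For $d=2$ and any value of $\int_{\Sp}f$,
\begin{equation}\label{degf}
 \int_Tf(m)D_3=\deg m\int_{\Sp}f .
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
Since $b/s$ is bounded, $b(\theta)\nu$ is a Lipschitz function of $m$, of class $C^1$ away from the poles. Thus i) follows from the chain rule.

If $f$ is smooth with mean zero, then $f$ times the area form equals $d\xi$ for a smooth one-form $\xi$ on $\Sp$. Extend $\xi$ to $\R^3$ with compact support. By Stokes' theorem, $\int_Td\xi(m)(\partial_jm,\partial_km)=0$ for smooth maps $m:T\to\R^3$, and by density for all maps in $H^1(T;\R^3)$. For maps into $\Sp$ this reads $\int_Tf(m)D_i=0$. A general $f$ of mean zero is the limit, outside the exceptional level sets, of uniformly bounded smooth functions of mean zero, and dominated convergence applies. Subtracting the mean of $f$ gives \eqref{degf}.
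\end{proof}

\section{The functional and its splitting}\label{sec:func}

We first dispose of the subcritical case. Making the dependence on $\kappa$ explicit, we have for $\kappa<\kappa_c$
\[
 \E_\kappa=\frac\kappa{\kappa_c}\E_{\kappa_c}+\Big(1-\frac\kappa{\kappa_c}\Big)\E_0 .
\]
Here $\E_0\ge0$, and $\E_0$ vanishes only on the constants named in the theorems. Moreover $h\le h_0\kappa^2$ implies $h\le h_0\kappa_c^2$. So both theorems for $\kappa<\kappa_c$ follow from the case $\kappa=\kappa_c$. \emph{From now on we assume $\kappa\ge\kappa_c$}, so that \eqref{defP} holds.

Since $2(1-c)\ge s^2$ and $\lambda+K+4h\ge\max P^2\ge\kappa^2$, we have
\begin{equation}\label{Plow}
 P\ge s\sqrt{\lambda+K+h}\ge\frac{\kappa s}2\qquad\text{on }[0,\pi].
\end{equation}
For $\kappa=1$, the triples $(K,h,\lambda)$ satisfying \eqref{defP} form a compact set. In particular $K,h,P\les1$ in that case.

For $\theta\in(0,\pi)$ we define
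\begin{equation}\label{defu}
 a(\theta):=\int_0^\theta\big(P(t)-2\kappa\sin^2t\big)\,dt,\qquad u:=\frac a{sP},\qquad v:=\frac{\kappa s}P,\qquad\mu:=2\pi\int_0^\pi\frac aP .
\end{equation}
By \eqref{defP}, $a(0)=a(\pi)=0$. The quantities $u$, $v$ and $\mu$ are invariant under dilations. The next proposition collects all that we need about them. Its proof is given in Section \ref{sec:1d}.

\begin{proposition}\label{prop:1d}
The following estimates hold.
\begin{itemize}
\item[i)] $|u|<1$ on $(0,\pi)$.
\item[ii)] If $h=0$ and $K>0$, then $u^2+v^2<1$ on $(0,\pi)$.
\item[iii)] $\mu\le0$, and $\mu=0$ if $h=0$. If $\kappa=1$ and $0<h\le1/2$, then $|\mu|\les h|\log h|^2$.
\item[iv)] $1-|u|\ges1$ on $[\pi/4,3\pi/4]$, and $\big|u+\frac{\pi-\theta}s\big|\les\sqrt{1-u^2}$ on $[\pi/2,\pi)$.
\end{itemize}
\end{proposition}

On $\{|m_3|<1\}$, let
\begin{equation}\label{defr}
 X:=\nabla\theta-P(\theta)\nu,\qquad w:=v(\theta)\,n+u(\theta)\,e_3,\qquad r:=\frac12|X|^2+\frac12|Y|^2+w\cdot(X\times Y).
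\end{equation}
On $\{|m_3|=1\}$, let $r:=\frac12P(\theta)^2$. We set $\Rm(m):=\int_Tr$.

\begin{lemma}\label{lem:split}
For every $m\in H^1(T;\Sp)$,
\begin{equation}\label{split}
 \E(m)+\frac\lambda2|T|=\begin{cases}\Rm(m)-\mu\deg m&\text{if }d=2,\\ \Rm(m)&\text{if }d=3\text{ and }h=0.\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
Let $e$ be the integrand in \eqref{energy} and let $b(\theta):=\int_0^\theta(P-\kappa)=a-\kappa sc$. We claim that a.e.
\begin{equation}\label{pointwise}
 e+\frac\lambda2=r+\dive(b(\theta)\nu)-w\cdot D .
\end{equation}
On $\{|m_3|=1\}$ both sides equal $P^2/2$ a.e. Elsewhere, by \eqref{frame}, \eqref{divb} and $\kappa c+b/s=uP$,
\begin{align*}
 e+\frac\lambda2-\dive(b\nu)&=\frac12|\nabla\theta|^2+\frac12|Y|^2+\frac12P^2-P\nu\cdot\nabla\theta+P(u\,n-v\,e_3)\cdot Y\\
 &=\frac12|X|^2+\frac12|Y|^2+P(u\,n-v\,e_3)\cdot Y .
\end{align*}
Since $w\times\nu=v\,e_3-u\,n$, the last term equals $-Pw\cdot(\nu\times Y)=w\cdot(X\times Y)-w\cdot D$. This proves \eqref{pointwise}.

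As a function on $\Sp$, the vector $w$ is bounded, by \eqref{Plow} and Proposition \ref{prop:1d} i). Its horizontal components have integral zero by rotational symmetry. Its third component has integral $\mu$, which vanishes if $h=0$. Integrating \eqref{pointwise} and using Lemma \ref{lem:null}, we obtain \eqref{split}.
\end{proof}

For $d=2$ the vector $X\times Y$ is vertical. Therefore, on $\{|m_3|<1\}$,
\begin{equation}\label{coercive}
 r\ge\frac12\big(|X|^2+|Y|^2\big)\cdot\begin{cases}1-|u|&\text{if }d=2,\\ 1-\sqrt{u^2+v^2}&\text{if }d=3.\end{cases}
\end{equation}
For $d=2$ we will also use the expansion in the frame $(n,\nu)$,
\begin{equation}\label{squares}
 2r=(X\cdot\nu-u\,Y\cdot n)^2+(X\cdot n+u\,Y\cdot\nu)^2+(1-u^2)|Y|^2 .
\end{equation}

\section{A rigidity result}\label{sec:rigidity}

We now identify the maps for which the remainder vanishes.

\begin{proposition}\label{prop:rigidity}
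Assume that $d=2$, or that $d=3$, $h=0$ and $K>0$. Let $m\in H^1_{\rm loc}(\R^d;\Sp)$. Then $r\ge0$. If $\kappa>\kappa_c$, then $r=0$ a.e.\ if and only if $m$ is a spiral. If $\kappa=\kappa_c$ and $m$ is periodic, then $r=0$ a.e.\ if and only if $m\equiv e_3$, or $h=0$ and $m\equiv-e_3$.
\end{proposition}

\begin{proof}
By \eqref{coercive} and Proposition \ref{prop:1d} i), ii), we have $r\ge0$, and on $\{|m_3|<1\}$ the equality $r=0$ is equivalent to
\begin{equation}\label{firstorder}
 \nabla\theta=P(\theta)\nu,\qquad Y=0 .
\end{equation}
The spirals satisfy \eqref{firstorder}. Indeed, the moving vector $\nu$ is the fixed vector of \eqref{spiral} where $\sin\Theta>0$, and its opposite where $\sin\Theta<0$. For the constants in the statement we have $P(\theta)=0$.

Conversely, let $r=0$ a.e. By \eqref{firstorder}, $m$ is Lipschitz. Let $U$ be a connected component of the open set $\{|m_3|<1\}$. Since $Y=0$, the vector $\nu$ is constant in $U$. Set $y(\theta):=\int_{\pi/2}^\theta P^{-1}$ and $I:=y((0,\pi))$. By \eqref{firstorder}, there is $t_0$ such that
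\[
 y(\theta(x))=x\cdot\nu-t_0\qquad\text{in }U .
\]
Thus $U$ is contained in the connected set $S:=\{x:\ x\cdot\nu-t_0\in I\}$. At a point of $S\cap\partial U$ this formula would give $|m_3|<1$ by continuity, which is impossible. Hence $U=S$.

If $\kappa>\kappa_c$, then $r\ge\lambda/2>0$ on $\{|m_3|=1\}$, so this set is negligible. The components $U$ are disjoint slabs of width $\ell$, and are therefore parallel. As they cover almost all of $\R^d$, they are adjacent. In each of them $\nu$ points from the face where $m=e_3$ to the face where $m=-e_3$. By continuity of $m$, the vector $\nu$ changes sign from one slab to the next, and $m$ is of the form \eqref{spiral}.

If $\kappa=\kappa_c$, then $P(\theta)=O(\theta)$ and $I$ is unbounded from below. For $x\in U$, the function $t\mapsto\theta(x-t\nu)$ is then strictly decreasing on $[0,\infty)$. This is impossible for a continuous periodic map, because $x-t\nu$ comes back arbitrarily close to $x$ modulo $\Lambda$ at arbitrarily large times. Hence $|m_3|\equiv1$, so $m$ is constant with $P(\theta)=0$.
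\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:zero} and of the last assertion of Theorem \ref{thm:field}]
By Lemma \ref{lem:split} and Proposition \ref{prop:1d} iii), we have $\E(m)+\frac\lambda2|T|\ge\Rm(m)$ if $h=0$, and also if $d=2$ and $\deg m\ge0$. For spirals and constants this is an equality, since $D=0$. Proposition \ref{prop:rigidity} concludes the proof.
\end{proof}

\begin{remark}\label{rem:skyrmion}
Inequality \eqref{main} fails for some fields, as is well known from \cite{BH}. Take $d=2$, $\kappa=1$, $K=0$ and $h=\pi^2/16$, so that $\kappa=\kappa_c$ and $\lambda=0$. On a large torus, the map given by $\theta=\pi(1-|x|/4)_+$ and $n=e_3\times x/|x|$ has degree $-1$ and energy
\[
 2\pi\Big(\frac{3\pi^2}4-2\pi-2+\frac12\int_0^\pi\frac{\sin^2t}t\,dt\Big)\approx-1.7 .
\]
\end{remark}

\section{The weak field result}\label{sec:field}

In this section $d=2$ and $\kappa=1\ge\kappa_c$. Replacing $\Lambda$ by an integer multiple does not change $\E(m)/|T|$, so we may assume that discs of radius $2$ are embedded in $T$. Minimizers of $\E$ in $H^1(T;\Sp)$, with no constraint on the degree, exist by the direct method. We will show that for them the remainder controls the degree.

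\begin{proposition}\label{prop:degree}
If $h>0$ is below a universal constant and $m$ minimizes $\E$, then
\[
 -\deg m\les h^{-3/5}\,\Rm(m).
\]
\end{proposition}

The proof requires three lemmas. The first one is standard, and its energy bound is the argument of Hardt, Kinderlehrer and Lin \cite{HKL}. We include it because the constants must not depend on $\Lambda$, $K$ or $h$.

\begin{lemma}\label{lem:reg}
Every minimizer $m$ of $\E$ is smooth, and $\|\nabla^jm\|_\infty\le C_j$ for $j\ge1$, with $C_j$ depending only on $j$.
\end{lemma}

\begin{proof}
We use the following extension result from the appendix of \cite{HKL}. If $B$ is a disc and $f\in H^1(B;\R^3)$ satisfies $|f|=1$ on $\partial B$, there is $\tilde f\in H^1(B;\Sp)$ with the same trace and $\int_B|\nabla\tilde f|^2\les\int_B|\nabla f|^2$.

Fix $x$ and let $G(\rho):=\int_{B_\rho(x)}|\nabla m|^2$. For a.e.\ $\rho<2$, let $f$ be the harmonic extension of $m|_{\partial B_\rho(x)}$. By Fourier series and $|m|=1$, its Dirichlet energy is bounded by a multiple of $\min(\rho G',(\rho G')^{1/2})$. The integrand of $\E$ lies between $\frac14|\nabla m|^2-C$ and $\frac34|\nabla m|^2+C$. Comparing $m$ with $\tilde f$, we thus find
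\[
 G(\rho)\les\min\big(\rho G'(\rho),(\rho G'(\rho))^{1/2}\big)+\rho^2 .
\]
Hence either $G(1)\les1$, or $G^2\les G'$ on $(1,2)$. In the second case, integrating $G'/G^2$ gives $G(1)\les1$ as well. Integrating $G\les\rho G'+\rho^2$ now yields $G(\rho)\les\rho^{2\alpha}$ for $\rho\le1$, with a universal $\alpha>0$. By Morrey's lemma, $m$ is bounded in $C^{0,\alpha}$.

The Euler--Lagrange equation has the form $\Delta m=F(m,\nabla m)$, with $F$ polynomial and $|F|\les1+|\nabla m|^2$. Continuous weak solutions of such systems are smooth \cite[Chapter 8]{LU}. Let $M:=\max|\nabla m|$ be attained at $x$, and suppose $M\ge1$. On the unit disc, $m(x+\cdot/M)$ has bounded gradient and Laplacian, so it is locally bounded in $C^{1,1/2}$. Its gradient at the origin has norm one, so its oscillation is $\ges1$. This oscillation is also $\les M^{-\alpha}$, whence $M\les1$. Interior elliptic estimates give the bounds on higher derivatives.
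\end{proof}

Where $\nabla m_3\neq0$, we orient the level lines of $m_3$ so that smaller values of $m_3$ lie on the left. We denote by $\tau$ their unit tangent and by $k$ their curvature. The second lemma says that level lines are almost straight where the remainder is small.

\begin{lemma}\label{lem:straight}
Let $m$ minimize $\E$, let $|m_3(x)|\le1/2$ and let $\int_{B_1(x)}r\le\varepsilon$, with $\varepsilon$ below a universal constant. Then, at the point $x$,
\[
 \nabla m_3\ne0,\qquad\tau\cdot n>0,\qquad|k|\les\varepsilon^{1/3}.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:reg}, we have $\theta\in[\pi/4,3\pi/4]$ in a disc $B\subset B_1(x)$ of universal radius centered at $x$. In $B$ we have $P\ges1$ by \eqref{Plow}, and $X$, $Y$ are bounded in $C^5$. By \eqref{coercive} and Proposition \ref{prop:1d} iv), $\int_B|X|^2+|Y|^2\les\varepsilon$. The interpolation inequality $\|f\|_{C^1(B)}\les\|f\|_{L^2(B)}^{2/3}\|f\|_{C^5(B)}^{1/3}$ gives
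\[
 |X|+|\nabla X|+|Y|\les\varepsilon^{1/3}\qquad\text{in }B .
\]
In particular $\nabla\theta=P(\nu+X/P)$ does not vanish. The left normal $\nabla\theta/|\nabla\theta|$ of the level line is close to $\nu$, so $\tau$ is close to $n$. Finally, $|k|\les|\nabla\nu|+|\nabla(X/P)|\les\varepsilon^{1/3}$, since $|\nabla\nu|=|Y|/s$.
\end{proof}

The third lemma bounds from below the cost of a large region magnetized against the field.

\begin{lemma}\label{lem:disc}
Let $h>0$ be below a universal constant and let $\rho:=h^{-1/5}$. If $m\in H^1(B_\rho;\Sp)$ satisfies $m_3\le0$, then $\int_{B_\rho}r\ges h^{3/5}$.
\end{lemma}

\begin{proof}
The field $\Psi:=(\theta-\pi)\nu$ is a smooth function of $m$ on the lower hemisphere, and $|\Psi|\les s\les P$ by \eqref{Plow}. As in \eqref{divb}, on $\{m_3>-1\}$ we have
\[
 \dive\Psi=P+(X\cdot\nu-u\,Y\cdot n)+\Big(u+\frac{\pi-\theta}s\Big)Y\cdot n .
\]
By \eqref{squares} and Proposition \ref{prop:1d} iv), this gives $|\dive\Psi-P|\les\sqrt r$. The same bound holds a.e.\ on $\{m_3=-1\}$, where $\dive\Psi=0$ and $P=\sqrt{2r}$.

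Take the center of the disc as the origin and let $\zeta:=1-|x|/\rho$. Multiplying by $\zeta^2$ and integrating by parts, we get
\[
 \int_{B_\rho}\zeta^2P\le\frac C\rho\int_{B_\rho}\zeta P+C\rho\Big(\int_{B_\rho}r\Big)^{1/2}.
\]
In the first term on the right, the region $\{\zeta\ge2C/\rho\}$ contributes at most half of the left-hand side. The remaining annulus has area $\les\rho$ and contributes $\les\rho^{-1}$. Since $P^2\ge2h(1-c)\ge2h$, we obtain
\[
 \rho^2\sqrt h\les\rho^{-1}+\rho\Big(\int_{B_\rho}r\Big)^{1/2}.
\]
For small $h$, the term $\rho^{-1}=h^{1/5}$ is absorbed by $\rho^2\sqrt h=h^{1/10}$. Hence $\int_{B_\rho}r\ges\rho^2h=h^{3/5}$.
\end{proof}

We will combine these lemmas with the theorem of Pestov and Ionin \cite{PI}: \emph{if a smooth simple closed plane curve has curvature at most $1/\rho$ in absolute value, then the region it encloses contains an open disc of radius $\rho$.}

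\begin{proof}[Proof of Proposition \ref{prop:degree}]
Let $\varepsilon:=c_0h^{3/5}$, where the universal constant $c_0$ is so small that Lemma \ref{lem:straight} gives $|k|\le h^{1/5}$. Let
\[
 Z:=\Big\{x\in T:\ \int_{B_1(x)}r>\varepsilon\Big\},\qquad Z':=\Big\{x\in T:\ \int_{B_2(x)}r>\varepsilon\Big\}.
\]
Then $B_1(x)\subset Z'$ for $x\in Z$, and by Fubini's theorem
\begin{equation}\label{badset}
 |Z'|\le4\pi\varepsilon^{-1}\Rm(m)\les h^{-3/5}\Rm(m).
\end{equation}

We first choose a slice. By Lemma \ref{lem:reg}, $(1+|k|)|\nabla m_3|\le|\nabla m_3|+|\nabla^2m_3|\les1$. The coarea formula and Sard's theorem therefore provide a regular value $t\in(-1/2,0)$ of $m_3$ such that $\Gamma:=\{m_3=t\}$ satisfies
\begin{equation}\label{slice}
 \int_{\Gamma\cap Z'}(1+|k|)\,d\mathcal H^1\les|Z'| .
\end{equation}
The set $\Gamma$ is a finite union of disjoint smooth closed curves $\gamma$, and it is the oriented boundary of $\Omega:=\{m_3<t\}$.

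We next compare the degree with the Euler characteristic $\chi(\Omega)$. Write $\ind(n,\gamma)$ and $\ind(\tau,\gamma)$ for the winding numbers of $n$ and $\tau$ along $\gamma$. On $\overline\Omega$, the two-form $D_3\,dx_1\wedge dx_2$ is the differential of the smooth one-form $-(1+c)\,d\varphi$. By \eqref{degf}, $\int_\Omega D_3=2\pi(1+t)\deg m$. The theorems of Stokes and Gauss--Bonnet thus give
\[
 -\deg m=\sum_\gamma\ind(n,\gamma),\qquad\chi(\Omega)=\sum_\gamma\ind(\tau,\gamma).
\]
Let $\psi$ be the angle from $\tau$ to $n$ along $\gamma$. Its derivative in arc length satisfies $|\psi'|\les1+|k|$. Computing its winding number on a half circle, we find
\[
 \ind(n,\gamma)-\ind(\tau,\gamma)=\frac1\pi\int_{\gamma\cap\{\tau\cdot n<0\}}\psi'\,d\mathcal H^1 .
\]
By Lemma \ref{lem:straight}, $\Gamma\cap\{\tau\cdot n<0\}\subset Z$. Summing over $\gamma$ and using \eqref{slice}, we obtain
\begin{equation}\label{euler}
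 -\deg m\le\chi(\Omega)+C|Z'| .
\end{equation}

It remains to estimate $\chi(\Omega)$. It is at most the number of components of $\Omega$ which are topological discs, since all other components have non-positive Euler characteristic. We distinguish two kinds of discs.

Suppose that the boundary $\gamma$ of the component contains a point $x\in Z$. Either $\gamma$ leaves $B_1(x)$, and then it has length at least one in $B_1(x)$, or it stays in $B_1(x)$, and then $\int_\gamma|k|\ge2\pi$. In both cases it contributes at least one to the left-hand side of \eqref{slice}. The number of such components is therefore $\les|Z'|$.

Suppose instead that $\gamma\cap Z=\emptyset$. The component lifts isometrically to a plane region bounded by a simple closed curve with $|k|\le h^{1/5}$. By the Pestov--Ionin theorem it contains a disc of radius $h^{-1/5}$, and by Lemma \ref{lem:disc} it contributes $\ges h^{3/5}$ to $\Rm(m)$. The components being disjoint, there are $\les h^{-3/5}\Rm(m)$ of this kind.

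Together with \eqref{badset} and \eqref{euler}, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:field}]
Let $m$ minimize $\E$. By Proposition \ref{prop:1d} iii) and Proposition \ref{prop:degree},
\[
 \mu\deg m=|\mu|(-\deg m)\le Ch^{2/5}|\log h|^2\,\Rm(m)\le\frac12\Rm(m),
\]
provided $h\le h_0$ with $h_0$ small and universal. Lemma \ref{lem:split} then gives
\begin{equation}\label{half}
 \E(m)+\frac\lambda2|T|\ge\frac12\Rm(m)\ge0 .
\end{equation}
So \eqref{main} holds for minimizers, and hence for all maps. A map for which \eqref{main} is an equality is itself a minimizer. It satisfies $\Rm(m)=0$ by \eqref{half}, and Proposition \ref{prop:rigidity} identifies it. The converse and the last assertion were proved in Section \ref{sec:rigidity}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:large}]
Let $\varrho:=L/(2\ell)$ and define $z\in\Z^2$ by $z_1:=\lfloor\varrho\rfloor$ and $z_2:=\lfloor(\varrho^2-z_1^2)^{1/2}\rfloor$. Then $0\le\varrho^2-|z|^2\le2\sqrt{2\varrho}$, so that $\sigma:=|z|/\varrho=1+O(L^{-3/2})$. If $\bar m$ is a spiral with direction $z/|z|$, the map $\bar m(\sigma\,\cdot)$ is $L\Z^2$-periodic, has degree zero, and satisfies $r=\frac12(\sigma-1)^2P^2$ a.e. We use it as a competitor. By Lemma \ref{lem:split} and \eqref{half}, which also holds for $h=0$, we get $\Rm(m^L)=O(L^{-1})$.

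By Lemma \ref{lem:reg}, a subsequence of $m^{L_j}(x_j+\cdot)$ converges in $C^\infty_{\rm loc}$ to some map $m$. The densities $r$ converge to that of $m$ at all points where $|m_3|<1$. Since $r=P^2/2+O(|\nabla m|)$ for bounded gradients, they also converge at all points where $\nabla m=0$, and thus a.e. By Fatou's lemma, $r=0$ a.e.\ for $m$. Hence $m$ is a spiral by Proposition \ref{prop:rigidity}.
\end{proof}

\section{Estimates for the one-dimensional problem}\label{sec:1d}

This section is devoted to the proof of Proposition \ref{prop:1d}. We take $\kappa=1$, and primes denote derivatives in $\theta$. Let $P_0:=P(0)=\sqrt\lambda$ and $P_\pi:=P(\pi)=\sqrt{\lambda+4h}$. Since $P\ge P_0$ and $P\ge P_\pi\sin(\theta/2)$, it follows from \eqref{defP} that
\begin{equation}\label{ends}
 P_0\le1,\qquad P_\pi\le\pi/2 .
\end{equation}

\begin{proof}[Proof of i)]
We have to show that $sP-a$ and $sP+a$ are positive on $(0,\pi)$. Both vanish at $0$ and $\pi$. Using $PP'=s(Kc+h)$, we compute
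\begin{equation}\label{gpm}
 (sP-a)'=\frac{s^2}P\,g_-(c),\qquad(sP+a)'=-\frac{s^2}P\,g_+(c),
\end{equation}
where, regarding $P$ as a function of $c$,
\[
 g_-(c):=2P+3h+K(2c-1)-\frac{\lambda+4h}{1+c},\qquad g_+(c):=2P-3h-K(2c+1)-\frac\lambda{1-c}.
\]
The function $P^2=\lambda+K(1-c^2)+2h(1-c)$ is concave in $c$. Hence so are $P$, $g_-$ and $g_+$. By \eqref{ends}, and because $K$, $h$, $\lambda$ do not all vanish,
\begin{equation}\label{gends}
 g_-(1)=P_0\Big(2-\frac{P_0}2\Big)+h+K>0,\qquad g_+(-1)\ge P_\pi\Big(2-\frac34P_\pi\Big)+K>0 .
\end{equation}
As $c\to-1$, $g_-$ tends to $-\infty$ if $\lambda+4h>0$ and to $-3K<0$ otherwise. As $c\to1$, $g_+$ tends to $-\infty$ if $\lambda>0$ and to $-3(h+K)<0$ otherwise. By concavity, each of $g_\pm$ changes sign exactly once. In view of \eqref{gpm}, both $sP-a$ and $sP+a$ first increase strictly and then decrease strictly, so they are positive.
\end{proof}

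\begin{proof}[Proof of ii)]
For $h=0$ we have $P(\pi-\theta)=P(\theta)$ and $a(\pi-\theta)=-a(\theta)$, so it is enough to consider $\theta\in(0,\pi/2]$. Let $P_1:=\sqrt{\lambda+K}$. Then $P^2=P_0^2c^2+P_1^2s^2$, and $P$ has mean one on $(0,\pi/2)$. From $K>0$, from $P\ge P_0c^2+P_1s^2$ and from the Cauchy--Schwarz inequality we get, respectively,
\begin{equation}\label{means}
 P_0<1<P_1,\qquad P_0+P_1\le2,\qquad P_0^2+P_1^2\ge2 .
\end{equation}
In particular $M:=\sqrt{P^2-s^2}$ is positive, and the claim is equivalent to $|a|<sM$.

The function $a'/s^2=P/s^2-2$ is decreasing on $(0,\pi/2)$, and $a(0)=a(\pi/2)=0$. Hence $a\ge0$ there, and it suffices to prove that $q:=(sM-a)'$ is positive on $(0,\pi/2)$. Let $y:=M/c$. Since $M^2=\lambda+(K-1)s^2$, we have
\[
 q=2c^2y+2s^2-\frac{P_0^2}y-P,\qquad P^2=c^2y^2+s^2,\qquad y^2=P_0^2+(P_1^2-1)\frac{s^2}{c^2}.
\]
If $y\ge1$, then $1\le P\le y$. As $P<P_1$ and $t\mapsto t+P_0^2/t$ is strictly increasing for $t\ge1$, \eqref{means} gives
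\[
 q\ge2-\frac{P_0^2}P-P>2-\frac{P_0^2}{P_1}-P_1\ge2-P_0-P_1\ge0 .
\]
If $y<1$, we use $yP\le\frac12(y^2+P^2)=y^2+\frac12s^2(1-y^2)$ and obtain
\[
 yq\ge y^2-P_0^2+2s^2y(1-y)-\frac12s^2(1-y^2).
\]
By \eqref{means}, $y^2-P_0^2\ge(P_1^2-1)s^2\ge(1-P_0^2)s^2\ge(1-y^2)s^2$. Thus $q>0$ in this case too.
\end{proof}

\begin{proof}[Proof of iii)]
For $\theta\in(0,\pi/2)$, let $\bar P(\theta):=P(\pi-\theta)$ and $\bar a(\theta):=-a(\pi-\theta)=\int_0^\theta(\bar P(t)-2\sin^2t)\,dt$. Then
\[
 -\frac\mu{2\pi}=\int_0^{\pi/2}\Big(\frac{\bar a}{\bar P}-\frac aP\Big),\qquad\bar P^2-P^2=4hc .
\]
This shows that $\mu=0$ if $h=0$. In general $P$ is non-decreasing on $(0,\pi/2)$, so $\bar P^2/P^2=1+4hc/P^2$ is non-increasing. For $0<t\le\theta$ we therefore have
\[
 \frac{\bar P(t)}{\bar P(\theta)}\ge\frac{P(t)}{P(\theta)}\qquad\text{and}\qquad-\frac{2\sin^2t}{\bar P(\theta)}\ge-\frac{2\sin^2t}{P(\theta)} .
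\]
Adding these inequalities and integrating in $t$ gives $\bar a/\bar P\ge a/P$. Hence $\mu\le0$.

Let now $0<h\le1/2$. By \eqref{Plow} and $\bar P^2\ge2h$ we have $\bar P\ges\theta+\sqrt h$, so that $\int_0^{\pi/2}\bar P^{-1}\les|\log h|$. Since $0\le\bar P-P\le4h/\bar P$, it follows that $0\le\bar a-a\les h|\log h|$. By i) and \eqref{Plow}, $|a|/P\le s\le2\bar P$. Consequently
\[
 \frac{\bar a}{\bar P}-\frac aP=\frac{\bar a-a}{\bar P}-\frac aP\,\frac{\bar P-P}{\bar P}\les\frac{h|\log h|}{\bar P},
\]
and one more integration gives $|\mu|\les h|\log h|^2$.
\end{proof}

\begin{proof}[Proof of iv)]
Recall that $(K,h,\lambda)$ ranges over a compact set. By \eqref{Plow}, $u$ is jointly continuous in these parameters and in $\theta\in(0,\pi)$. Thus, by i), for each $\delta>0$ the function $1-|u|$ has a positive lower bound on $[\delta,\pi-\delta]$ which depends only on $\delta$. This proves the first claim, and reduces the second one to $\theta\in[\pi-\delta,\pi)$ for a universal $\delta$ of our choice.

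The function $g_+$ is jointly continuous in the parameters and in $c\in[-1,0]$. By \eqref{gends} we can choose $\delta\le1/4$ such that $g_+(\cos\theta)\ges1$ for $\theta\ge\pi-\delta$. For these $\theta$, \eqref{gpm} and $P\les1$ yield
\[
 sP(1+u)=\int_\theta^\pi\frac{\sin^2t}{P(t)}\,g_+(\cos t)\,dt\ges s^3,
\]
so that $1+u\ges s^2$. Moreover $P\ge s/2\ge2s^2$ on $[\pi-\delta,\pi]$. Hence $a\le0$ there, which gives $u\le0$ and $1+u\le1-u^2$. Since $(\pi-\theta)/s=1+O(s^2)$, we conclude that
\[
 \Big|u+\frac{\pi-\theta}s\Big|\les1+u\le\sqrt{1-u^2}.\qedhere
\]
\end{proof}

\end{document}
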